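\documentclass[11pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\di}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\bs}{\setminus}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[The Levi problem in complex surfaces]{The Levi problem for smoothly bounded domains in complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a relatively compact pseudoconvex domain with $\cC^\infty$ boundary in a complex surface is holomorphically convex if one of its boundary points is strongly pseudoconvex. This was known for real analytic boundaries. More generally, holomorphic convexity can fail only if the boundary is Levi-flat and its foliation has an invariant measure of full support.
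\end{abstract}
\maketitle

\section{Introduction}

A smoothly bounded, relatively compact domain in a complex manifold is {\em pseudoconvex} if the Levi form of its boundary is nonnegative. The Levi problem asks when such a domain is holomorphically convex. By a theorem of Grauert \cite{G1} it suffices that the Levi form be positive everywhere. Some positivity is needed, since Grauert also found domains with Levi-flat boundary on which all holomorphic functions are constant. See \cite{N2} and \cite{Siu} for the history.

It is a classical question whether a single strongly pseudoconvex boundary point is enough. In higher dimensions the answer is negative (\cite{G2}; see \S 7). In dimension two, Diederich and Ohsawa \cite{DO} gave a positive answer in 1982 for domains with connected {\em real analytic} boundary. The weakly pseudoconvex points then form a proper real analytic subset of the boundary. For a smooth boundary this set can have interior points, or contain a Cantor family of complex curves. As far as we know, the smooth case has remained open. Later results require other hypotheses, such as a real analytic plurisubharmonic exhaustion function \cite{MST} or the absence of certain positive currents \cite{Si}.

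In this paper we settle the smooth case. Recall that a complex manifold is {\em $1$-convex} if it has a smooth exhaustion function which is strongly plurisubharmonic off a compact set.

\begin{theorem}\label{t1.1}
Let $\Omega$ be a relatively compact pseudoconvex domain with $\cC^\infty$ boundary in a complex surface $X$. If $b\Omega$ is strongly pseudoconvex at some point, then $\Omega$ is $1$-convex. Hence $\Omega$ is holomorphically convex, and it is Stein unless it contains a compact analytic set of positive dimension.
\end{theorem}

The surface $X$ need not be compact or K\"ahler, and $b\Omega$ is not assumed to be connected. Theorem \ref{t1.1} is a special case of the following alternative, proved in \S 3.

\begin{theorem}\label{t1.2}
For every relatively compact pseudoconvex domain $\Omega$ with nonempty $\cC^\infty$ boundary in a complex surface, at least one of the following holds:
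\begin{itemize}
\item[(a)] $\Omega$ is $1$-convex.
\item[(b)] $b\Omega$ is Levi-flat, and its Levi foliation has a holonomy invariant transverse measure with full support and without atoms.
\end{itemize}
\end{theorem}

Grauert's Levi-flat examples satisfy (b). For real analytic Levi-flat hypersurfaces in algebraic surfaces which carry no invariant measure at all, (a) was proved by Canales Gonz\'alez \cite{Ca}; see also Brunella \cite{Br}.

We also determine when the exhaustion function can be obtained from a defining function. Let $\omega$ be the fundamental form of a Hermitian metric on $X$.

\begin{theorem}\label{t1.3}
Let $\Omega$ be as in Theorem \ref{t1.2}, and assume that {\rm (b)} fails. The following are equivalent:
\begin{itemize}
\item[(i)] $b\Omega$ contains no compact complex curve.
\item[(ii)] There are a smooth defining function $\rho$ and a constant $c>0$ such that $dd^c(-\log(-\rho))\ge c\,\omega$ on $\Omega$ near $b\Omega$.
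\end{itemize}
In this case $-(-\rho)^a$ is strongly plurisubharmonic on $\Omega$ near $b\Omega$ for all small $a>0$.
\end{theorem}

Our approach is related to an idea of Forstneri\v c and Laurent-Thi\'ebaut \cite{FL}. They showed that a closed one-form defining the foliation of a Levi-flat hypersurface amounts to an asymptotically pluriharmonic defining function. They found such forms by studying holonomy, and they absorbed the remaining errors with a strongly plurisubharmonic function. We use a similar correspondence along those leaves which happen to lie in a pseudoconvex boundary. It expresses the smallest eigenvalue of the Levi form of $-\log(-\rho)$ through the infinitesimal holonomy (\S 3). If no choice of $\rho$ makes this eigenvalue positive, then some positive measure multiple of $d^c\rho|_{b\Omega}$ is a closed one-form (\S 4, \S 5). Its support is either the whole boundary or contains a compact curve. Near a compact curve we find a strongly plurisubharmonic function which absorbs the errors, unless the boundary is fibered by such curves (\S 6).

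Several steps adapt known arguments. Duality between currents and subharmonic functions goes back to Sullivan \cite{Su} and was applied to the Levi problem by Sibony \cite{Si}. Proposition \ref{p4.3} is a version of the invariance principle of Ledrappier \cite{Le}, established for foliations by Deroin and Kleptsyn \cite{DK}. Lemma \ref{l5.1} follows Denjoy, Schwartz and Sacksteder \cite{Sa}. Our plane field need not be integrable on any open set, so we give full proofs. The use of Ueda theory for curves in the boundary comes from \cite{DO}.

\section{Preliminaries}

Smooth means $\cC^\infty$. We fix a complex surface $(X,J)$ with a Hermitian metric, and a pseudoconvex domain $\Omega=\{\rho<0\}\Subset X$, where $\rho$ is smooth and $d\rho\ne0$ on $M=b\Omega$. We write $d^c=i(\overline\di-\di)$, and $\cL_v(\xi)=dd^cv(\xi,J\xi)$ for the Levi form of a function $v$.

The one-form $\eta=d^c\rho|_{TM}$ has kernel $T^\C M=TM\cap J(TM)$. Vector fields and paths tangent to $T^\C M$ are called {\em horizontal}. For $p\in M$ we set
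\[
\Delta v(p)=\cL_v(\xi),\qquad \xi\in T^\C_pM,\quad |\xi|=1 .
\]
Along a complex curve contained in $M$, this is the Laplacian of the restriction of $v$ to the curve. The function $\lambda=\Delta\rho$ is nonnegative, and $\eta\wedge d\eta$ is $\lambda$ times a positive volume form on $M$. The compact set
\[
\Sigma=\{p\in M\colon \lambda(p)=0\}
\]
does not depend on $\rho$, and it contains all complex curves lying in $M$. A {\em compact curve} will mean a compact, connected, nonsingular complex curve.

Besides standard elliptic theory and measure theory, we use three results.

\begin{theorem}[Grauert \cite{G1}, Narasimhan \cite{N1}]\label{grauert}
A $1$-convex manifold is holomorphically convex. It is Stein if it contains no compact analytic set of positive dimension.
\end{theorem}

\begin{theorem}[Ueda {\cite[Theorems 1 and 3]{Ue}}]\label{ueda}
Let $C$ be a compact curve with holomorphically trivial normal bundle in a complex surface. Then $C$ has a neighborhood $V$ on which one of the following exists:
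\begin{itemize}
\item[(1)] a smooth strongly plurisubharmonic function on $V\bs C$ tending to $+\infty$ at $C$;
\item[(2)] a holomorphic function on $V$ with divisor $C$.
\end{itemize}
\end{theorem}

These two cases correspond to curves of finite and of infinite Ueda type. For the next statement, an {\em exterior normal} to a closed set $K$ at $p\in K$ is a vector $q-p\neq0$ such that the open ball with center $q$ and radius $|q-p|$ misses $K$.

\begin{theorem}[Bony {\cite[Th\'eor\`eme 2.1]{Bo}}]\label{bony}
Let $K$ be a closed subset of an open set in $\R^n$, and let $Y$ be a smooth vector field which is orthogonal to all exterior normals to $K$. Then every integral curve of $Y$ meeting $K$ lies in $K$.
\end{theorem}

The computation in the following lemma is familiar from work on the Diederich--Forn\ae ss index; compare \cite{OS}, \cite{Liu} and \cite{AY}.

\begin{lemma}\label{l2.4}
Let $u=-\log(-\rho)$, and let $\Lambda(q)$ be the smallest eigenvalue of $\cL_u$ at $q\in\Omega$.
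\begin{itemize}
\item[(i)] $\Lambda$ is bounded below near $M$.
\item[(ii)] There is a continuous function $\kappa=\kappa_\rho$ on $\Sigma$ such that $\Lambda(q)\to\kappa(p)$ when $q$ tends to $p\in\Sigma$ along a smooth path transverse to $M$. For $f\in\cC^\infty(X,\R)$ we have
\begin{equation}\label{change}
\kappa_{e^{-f}\rho}=\kappa_\rho+\Delta f .
\end{equation}
\item[(iii)] Suppose that $p\in M\bs\Sigma$, or that $p\in\Sigma$ and $\kappa(p)>0$. Then $p$ has a neighborhood $V$ such that $\inf_{V\cap\Omega}\Lambda>0$ and $-(-\rho)^a$ is strongly plurisubharmonic on $V\cap\Omega$ for all small $a>0$.
\item[(iv)] A connected nonsingular complex curve in $\overline\Omega$ which meets $M$ lies in $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Near a point of $M$ choose a unitary frame $e_1,e_2$ with $\di\rho(e_1)=0$, and let $(\rho_{jk})$ be the matrix of $\cL_\rho$. Put $\delta=-\rho$ and $g=|d\rho|^2$. If $\pi$ is a smooth retraction onto $M$, then $\rho_{11}=\lambda\circ\pi+\delta k$ for a smooth function $k$. The matrix of $\cL_u$ is
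\[
\begin{pmatrix}\rho_{11}/\delta&\rho_{12}/\delta\\ \rho_{21}/\delta&\rho_{22}/\delta+g/\delta^2\end{pmatrix}.
\]
Fix $c\in\R$. For small $\delta$, taking the Schur complement shows that $\Lambda\ge c$ if and only if
\begin{equation}\label{schur}
\frac{\lambda\circ\pi}{\delta}+k-\frac{|\rho_{12}|^2}{g+\delta\rho_{22}-c\delta^2}\ \ge\ c .
\end{equation}
Since $\lambda\ge0$, this proves (i). Along a transverse path ending at $p\in\Sigma$ we have $\lambda\circ\pi=O(\delta^2)$, because $\lambda$ has a minimum at $p$. So $\Lambda$ tends to $\kappa=k-|\rho_{12}|^2/g$. Replacing $\rho$ by $e^{-f}\rho$ adds $\cL_f$ to the matrix. This changes the left side of \eqref{schur} by $\Delta f(p)+o(1)$ and proves (ii).

The first claim in (iii) follows from \eqref{schur}. So does the second, since the Levi form of $-(-\rho)^a$ is a positive multiple of the above matrix with $g$ replaced by $(1-a)g$.

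Finally, on $\overline\Omega$ near $M$ we have $\cL_\rho(\xi)\ge-A\bigl(|\rho|\,|\xi|^2+|\di\rho(\xi)|\,|\xi|\bigr)$ for a constant $A$. The restriction of $\rho$ to a curve in $\overline\Omega$ therefore satisfies $\Delta\rho+A'|\nabla\rho|-A\rho\ge0$ near $M$, where $\Delta$ is the Laplacian of the curve. Hopf's strong maximum principle gives (iv).
\end{proof}

\section{Asymptotically pluriharmonic functions and exhaustions}

In this section we prove the main theorems, postponing the proofs of Propositions \ref{p3.4} and \ref{p3.5}. We start with an analogue of \cite[Proposition 3.1]{FL} along a single curve.

\begin{proposition}\label{p3.1}
Let $L\subset M$ be a nonsingular complex curve. Near each point of $L$ there are holomorphic coordinates $(z,w)$ and a smooth real function $\varphi(z)$ such that $L=\{w=0\}$ and
\begin{equation}\label{normal}
\rho=-e^{\varphi(z)}\Im w+O(|w|^2).
\end{equation}
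At the points of $L$ we have
\begin{equation}\label{leaf}
d\eta=d\varphi\wedge\eta,\qquad \kappa=-\Delta\varphi .
\end{equation}
In particular, $\alpha=d\varphi|_{TL}$ is a globally defined closed one-form on $L$.
\end{proposition}

\begin{proof}
In any coordinates with $L=\{w=0\}$ we have
\[
\rho=-e^{\varphi(z)}\Im(e^{-i\theta(z)}w)+O(|w|^2)
\]
with real functions $\varphi$ and $\theta$. Multiplying $w$ by a nonvanishing holomorphic function of $z$ changes $\theta$ by a harmonic function, and every harmonic function occurs locally in this way. So \eqref{normal} will follow once we show that $\theta$ is harmonic.

To check this at $z=0$ we may assume $\theta=c|z|^2+O(|z|^3)$. Write $w=x+iy$. Then $\Omega$ has the local defining function $\rho_0=\psi(z,x)-y$, where $\psi=x\tan\theta+O(x^2)$. At the point of $M$ over $(0,x)$ the complex tangent line is spanned by $\di_z+O(x^2)\di_w$. The complex Hessian of $\rho_0$ on this vector equals $cx+O(x^2)$. It is nonnegative for both signs of $x$, so $c=0$.

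Now let $\theta=0$. Then $\psi=O(x^2)$ and $\rho=e^{\tilde\varphi}\rho_0$ with $\tilde\varphi|_L=\varphi$. On $M$ we get $\eta=e^{\tilde\varphi}(dx+O(x^2))$, which gives the first formula in \eqref{leaf}. On $\{x=0\}$ both $dd^c\rho_0$ and $d\rho_0\wedge d^c\rho_0$ are multiples of $i\,dw\wedge d\bar w$. Hence $\kappa_{\rho_0}=0$ on $L$, and \eqref{change} gives the second formula.
\end{proof}

The periods of $\alpha$ are the logarithms of the infinitesimal holonomy of $L$, up to sign. We next dispose of disconnected boundaries. For K\"ahler manifolds an argument of this kind is due to Grauert and Riemenschneider \cite{GR}. In dimension two any Hermitian metric will do.

\begin{proposition}\label{p3.2}
If $M$ is disconnected, then $T^\C M$ is the kernel of a smooth, closed, nowhere vanishing one-form. In particular, {\rm (b)} in Theorem \ref{t1.2} holds.
\end{proposition}

\begin{proof}
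The operator $v\mapsto dd^cv\wedge\omega$ is elliptic and has no term of order zero. So there is $v\in\cC^\infty(\overline\Omega)$ with $dd^cv\wedge\omega=0$ which equals $0$ on one component of $M$ and $1$ on the others. By Hopf's lemma $dv\ne0$ on $M$. Thus $d^cv|_{TM}=g\eta$, where $g$ has no zeros. Stokes' theorem gives
\[
\int_\Omega(dd^cv)^2=\int_M g^2\,\eta\wedge d\eta\ge0 .
\]
A nonzero traceless Hermitian $2\times2$ matrix has negative determinant. Hence $dd^cv=0$ on $\overline\Omega$, and $g\eta$ is closed.
\end{proof}

\begin{definition}
A {\em barrier} for a compact curve $C\subset M$ is a smooth strongly plurisubharmonic function $\Psi$, defined near $(V\cap\overline\Omega)\bs C$ for some neighborhood $V$ of $C$, such that $\Psi(q)\to+\infty$ as $q\in\overline\Omega\bs C$ approaches $C$.
\end{definition}

The first of the next two results is proved in \S 4 and \S 5, and the second in \S 6.

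\begin{proposition}\label{p3.4}
Assume that $M$ is connected and that {\rm (b)} in Theorem \ref{t1.2} fails. If a compact set $Z\subset\Sigma$ contains no compact curve, then $\kappa_\rho>0$ on $Z$ for some defining function $\rho$.
\end{proposition}

\begin{proposition}\label{p3.5}
Assume that $M$ is connected. Then either every compact curve in $M$ has a barrier, or $M$ is a smooth fiber bundle over a circle whose fibers are compact curves.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t1.2}]
Assume that (b) fails. Then $M$ is connected by Proposition \ref{p3.2}. A fibration by compact curves over a circle would give (b), so every compact curve $C\subset M$ has a barrier $\Psi_C$. After shrinking its neighborhood $V_C$ and subtracting a constant, we may assume that $\Psi_C$ is defined and negative near $bV_C\cap\overline\Omega$. The set
\[
W_C=C\cup\{q\in(V_C\cap\overline\Omega)\bs C\colon\Psi_C(q)>1\}
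\]
is open in $\overline\Omega$. Hence $Z=\Sigma\bs\bigcup_CW_C$ is compact, and it contains no compact curve. By Proposition \ref{p3.4} we can choose $\rho$ with $\kappa>0$ on $Z$. The compact set $\{p\in\Sigma\colon\kappa(p)\le0\}$ is then covered by finitely many sets $W_{C_1},\dots,W_{C_N}$.

Let $u=-\log(-\rho)$. By Lemma \ref{l2.4} (i) there is $A>0$ with $\cL_u(\xi)\ge-A|\xi|^2$ near $M$. Choose smooth convex nondecreasing functions $\chi_j$ which vanish on $(-\infty,0]$ and grow so fast that $u_j=\chi_j\circ\Psi_{C_j}$ satisfies
\[
\cL_{u_j}(\xi)\ge(A+1)|\xi|^2\quad\text{on }W_{C_j}\bs C_j .
\]
This is possible because the sets $\{1\le\Psi_{C_j}\le t\}$ in $V_{C_j}\cap\overline\Omega$ are compact. Extended by zero, $u_j$ is a smooth nonnegative plurisubharmonic function on $\Omega$.

The function $u+u_1+\dots+u_N$ exhausts $\Omega$. Near a point of $M\cap W_{C_j}$ it is strongly plurisubharmonic by the choice of $\chi_j$. Near any other point of $M$ it is so by Lemma \ref{l2.4} (iii). Thus $\Omega$ is $1$-convex.
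\end{proof}

Theorem \ref{t1.1} follows from Theorems \ref{t1.2} and \ref{grauert}.

\begin{proof}[Proof of Theorem \ref{t1.3}]
Again $M$ is connected. If (i) holds, apply Proposition \ref{p3.4} with $Z=\Sigma$ and then Lemma \ref{l2.4} (iii) to obtain (ii). If (ii) holds, then $\kappa>0$ on $\Sigma$, and the last assertion follows from Lemma \ref{l2.4} (iii). On a compact curve $C\subset M$ the form $d^c\varphi$ is globally defined, so \eqref{leaf} gives $\int_C\kappa\,dA=-\int_Cd(d^c\varphi)=0$. Hence no such curve exists.
\end{proof}

\section{Harmonic measures and holonomy}

Choose a smooth vector field $R$ on $M$ with $\eta(R)=1$, and let $\Phi_r$ be its flow. Take local coordinates $(x,s)=(x_1,x_2,s)$ in which $R=\di_s$, and let $Y_j=\di_{x_j}+a_j\di_s$ be horizontal for $j=1,2$. Starting from $(0,0,y)$, follow $Y_2$ for time $x_2$ and then $Y_1$ for time $x_1$. Write the endpoint as $(x,s(x,y))$. We use $(x,y)\in Q\times I$ as new coordinates, where $Q$ is a small square centered at $0$ and $I$ is an interval. In such an {\em adapted chart}
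\begin{equation}\label{chart}
\eta=e^{\varphi}(dy-b\,dx_2),\qquad e^\varphi=\di_ys,\qquad b|_{x_1=0}=0 .
\end{equation}
The sets $Q\times\{y\}$ are called {\em plaques}. A closed set $K\subset\Sigma$ is {\em saturated} if it is invariant under the flow of every smooth horizontal vector field on $M$. For example, a compact curve in $M$ is saturated.

\begin{lemma}\label{l4.1}
In an adapted chart a saturated set $K$ has the form $Q\times E$, with $E$ closed in $I$. The plaques in $K$ are complex curves, and on them $\alpha=d\varphi$ and $\kappa=-\Delta\varphi$, with $\varphi$ as in \eqref{chart}. A horizontal path in the chart which meets $K$ stays in one plaque.
\end{lemma}

\begin{proof}
The product form follows from the construction of the chart. Computing $\eta\wedge d\eta$ shows that $\di_{x_1}b$ is $\lambda$ times a nonvanishing function. Both $\lambda$ and $d\lambda$ vanish on $\Sigma$, so $\di_{x_1}b$ and $\di_{x_1}\di_yb$ vanish on $K$. Since $b=0$ for $x_1=0$, we get $b=\di_yb=0$ on $K$. Thus the plaques in $K$ are tangent to $T^\C M$, and $d\eta=d\varphi\wedge\eta$ along them. Comparison with \eqref{leaf} gives the two formulas. The last claim is uniqueness for the equation $y'=b\,x_2'$.
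\end{proof}

So a saturated set is laminated by complex curves, its {\em leaves}. We fix finitely many adapted charts covering $M$, each relatively compact in a larger adapted chart with the same coordinates. We also fix $r_0>0$ such that for every $p\in M$ one of these charts contains all points $\Phi_r(q)$ with $|r|\le r_0$ and $\operatorname{dist}(p,q)\le r_0$.

A probability measure $\mu$ on $\Sigma$ is {\em harmonic} if $\int\Delta f\,d\mu=0$ for all $f\in\cC^\infty(X)$. For foliations, the local description in the next lemma is due to Garnett \cite{Ga}.

\begin{lemma}\label{l4.2}
The support $K$ of a harmonic measure $\mu$ is saturated. In an adapted chart we have
\begin{equation}\label{garnett}
d\mu=h_y(x)\,dA_y(x)\,d\nu(y).
\end{equation}
Here $\nu$ is a Radon measure with support $E$, $dA_y$ is the area element of the plaque $Q\times\{y\}$, and $h_y$ is a positive harmonic function on this plaque with $h_y(0)=1$.
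\end{lemma}

\begin{proof}
Let $\psi$ be a smooth function with $\psi(p)=0$ at a point $p\in K$ and $\psi<0$ on $K\bs\{p\}$. We claim that $d\psi$ vanishes on $T^\C_pM$. Suppose not. Let $\chi(t)=e^{-1/t}$ for $t>0$ and $\chi(t)=0$ for $t\le0$, and put $f=\chi(\psi+\e)$. Then
\[
\Delta f=\chi''(\psi+\e)\,\bigl|d\psi|_{T^\C M}\bigr|^2+\chi'(\psi+\e)\,\Delta\psi .
\]
The set $K\cap\{\psi>-\e\}$ shrinks to $p$ as $\e\to0$, and $\chi''(t)/\chi'(t)\to\infty$ as $t\downarrow0$. So for small $\e$ we have $\Delta f>0$ on this set and $\Delta f=0$ on the rest of $K$. This contradicts harmonicity.

In local coordinates on $M$, any exterior normal to $K$ is proportional to the gradient of such a function $\psi$; use a smaller ball which touches $K$ at one point. Theorem \ref{bony} now shows that $K$ is saturated.

Disintegrate $\mu$ in the chart with respect to $y$, and test it on extensions to $X$ of products $f_1(x)f_2(y)$ with compact support. On $K$ we have $\Delta(f_1f_2)=f_2\,\Delta_yf_1$, where $\Delta_y$ is the Laplacian of the plaque. Letting $f_1$ run through a countable dense family, we see that almost every conditional measure is a weak solution of Laplace's equation on its plaque. Weyl's lemma gives \eqref{garnett}, after the factor $h_y(0)$ is moved into $\nu$.
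\end{proof}

We apply the lemma in the larger charts. By Harnack's inequality and interior estimates, the functions $h_y$, $1/h_y$ and the $x$-derivatives of $h_y$ are then uniformly bounded in our fixed charts. The leafwise one-form
\[
\tau=d_x\log h_y
\]
is defined $\mu$-almost everywhere and is bounded. It depends neither on the chart nor on the choice of $\rho$ and $R$.

On the orbit segment $\{x\}\times I$ we have the {\em transverse measure} $h_y(x)\,d\nu(y)$. It is independent of the chart: this follows from \eqref{garnett} for almost all $x$, and by continuity for all $x$. If $\tau=0$, then the transverse measure is $\nu$ for every $x$, so it is invariant under holonomy. In that case $\mu$ corresponds to the closed one-form $d\nu(y)$, a measure multiple of $\eta$.

\begin{proposition}\label{p4.3}
For every harmonic measure $\mu$ and every defining function $\rho$,
\[
\int|\tau|^2\,d\mu\le2\int\max(\kappa_\rho,0)\,d\mu .
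\]
\end{proposition}

\begin{proof}
We smooth the transverse measure at the scale $e^t$ and average over $t$. All constants are independent of $p\in K$ and of $t\le0$.

{\em Step 1: smoothing.} Let $m_p$ be the measure on $[-r_0,r_0]$ which corresponds to the transverse measure under $r\mapsto\Phi_r(p)$. Its total mass is bounded above. Since $\nu$ has support $E$ and $K$ is compact, $m_p([-r_0/2,r_0/2])$ is bounded below by a positive constant.

Put $\chi(r)=1/(1+r^2)$. Let $\zeta\ge0$ be a smooth even function, nonincreasing in $|r|$, equal to $1$ on $[-r_0/2,r_0/2]$ and supported in $(-r_0,r_0)$. Define
\[
U(p,t)=\int\chi(e^{-t}r)\,\zeta(r)\,dm_p(r),\qquad
dP_{p,t}=\frac{\chi(e^{-t}r)\,\zeta(r)\,dm_p(r)}{U(p,t)} .
\]
Thus $P_{p,t}$ is a probability measure. From the formula for $\chi$ we get
\begin{equation}\label{Ubounds}
U\ge c\,e^{2t},\qquad 0\le\di_tU\le2U
\end{equation}
with $c>0$. Hence the quantity
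\[
\e(p,t)=\int|r|\,dP_{p,t}+\frac{e^{2t}}{U(p,t)}
\]
is bounded.

{\em Step 2: derivatives along the leaves.} Given a function $F(p,t)$ on $K\times\R$ and a plaque $Q\times\{y_0\}\subset K$, restrict $F$ to the graphs $t=\varphi(x,y_0)+\text{const}$. Let $\cD F$ and $\cG F$ be the differential and the Laplacian of these restrictions, regarded as functions on the plaque. By Lemma \ref{l4.1} and the chain rule,
\begin{equation}\label{DG}
\begin{aligned}
\cD F&=dF+(\di_tF)\,\alpha,\\
\cG F&=\Delta F+\di_t\bigl(2\langle\alpha,dF\rangle+|\alpha|^2\di_tF\bigr)-\kappa\,\di_tF ,
\end{aligned}
\end{equation}
where $d$ and $\Delta$ act along the leaves for fixed $t$.

For $p=(x,y_0)$ we have
\[
U=\int\chi(e^{-t}r)\,\zeta(r)\,h_y(x)\,d\nu(y),\qquad r=s(x,y)-s(x,y_0),
\]
and $|r|$ is comparable to $|y-y_0|$. Since $e^\varphi=\di_ys$, on each of the above graphs $e^{-t}r$ is a constant multiple of $(y-y_0)G$, where
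\[
G=\frac{s(x,y)-s(x,y_0)}{(y-y_0)\,\di_ys(x,y_0)} .
\]
The function $G$ is smooth and positive, and it equals $1$ for $y=y_0$. So its $x$-derivatives are $O(|r|)$. Also $|r\chi'(r)|+|r^2\chi''(r)|=O(\chi(r))$ on $\R$. It follows that along the graphs the first and second $x$-derivatives of $\chi(e^{-t}r)$ are $O\bigl(|r|\,\chi(e^{-t}r)\bigr)$.

Terms in which $\zeta(r)$ is differentiated are supported in $|r|\ge r_0/2$, where $\chi(e^{-t}r)=O(e^{2t})$. Finally, $\Delta_{y_0}h_y=(\Delta_{y_0}-\Delta_y)h_y=O(|r|\,h_y)$. Differentiating under the integral sign therefore gives
\begin{equation}\label{approx}
\frac{\cD U}{U}=\int d_x\log h_y\;dP_{p,t}+O(\e(p,t)),\qquad
\frac{\cG U}{U}=O(\e(p,t)).
\end{equation}

{\em Step 3: small scales.} Fix an orbit segment and a bounded Borel function $f$ on it. We apply the differentiation theorems for Radon measures on the line \cite[Chapter 2]{Ma}. For almost every $p$ with respect to the transverse measure they give
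\[
\liminf_{\delta\to0}\frac{m_p([-\delta,\delta])}{\delta}>0,\qquad
\lim_{\delta\to0}\frac1{m_p([-\delta,\delta])}\int_{-\delta}^{\delta}|f(\Phi_r(p))-f(p)|\,dm_p=0 .
\]
The first relation implies $e^{2t}/U\to0$ as $t\to-\infty$.

The kernel $\chi(e^{-t}r)\zeta(r)$ is a positive superposition of the indicator functions of the intervals $[-\delta,\delta]$. For fixed $\delta_0>0$, the intervals with $\delta\ge\delta_0$ contribute $O(e^{2t})=o(U)$ to $U$. Hence $\int|r|\,dP_{p,t}\to0$ and $\int f(\Phi_r(p))\,dP_{p,t}\to f(p)$.

Take for $f$ the components of $d_x\log h_y$, and put $F=\log U$. By \eqref{approx} and Fubini's theorem,
\begin{equation}\label{limit}
\cD F\to\tau,\qquad \cG F=\frac{\cG U}{U}-|\cD F|^2\to-|\tau|^2\qquad(t\to-\infty)
\end{equation}
$\mu$-almost everywhere. Moreover, $\cD F$ and $\cG F$ are bounded. By \eqref{Ubounds} we have $0\le\di_tF\le2$, so $dF$ is bounded as well.

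{\em Step 4: integration.} For fixed $t$, the function $F$ and its leafwise derivatives are bounded. A partition of unity, \eqref{garnett} and Green's formula on the plaques give $\int\Delta F\,d\mu=0$.

Now integrate the second formula in \eqref{DG} with respect to $\mu$ and over $-T\le t\le0$, and divide by $T$. The middle term is the $t$-derivative of a bounded function, so it contributes $O(1/T)$. By \eqref{limit} and dominated convergence,
\[
\int|\tau|^2d\mu=\lim_{T\to\infty}\frac1T\int_{-T}^0\!\int\kappa\,\di_tF\,d\mu\,dt
\le2\int\max(\kappa,0)\,d\mu .\qedhere
\]
\end{proof}

\section{Invariant measures and compact leaves}

\begin{lemma}\label{l5.1}
Assume that $M$ is connected. Let $\mu$ be a harmonic measure with $\tau=0$ whose support $K$ contains no compact curve. Then the transverse measure has no atoms, and $K=M$.
\end{lemma}

\begin{proof}
If there were an atom, all plaques of the corresponding leaf would carry the same positive mass. This leaf would meet each of our charts in finitely many plaques, so it would be a compact curve. Hence there are no atoms. As there are finitely many charts, the mass of an orbit segment tends to zero uniformly with its length.

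Suppose that $K\ne M$. Then $K$ is not open, so in some chart a component of $I\bs E$ has an endpoint in $E$. We assume that it is the lower endpoint; the other case is symmetric. Let $L$ be the leaf containing this plaque, and for $q\in L$ put
\[
\ell(q)=\min\bigl(r_0,\ \inf\{r>0\colon\Phi_r(q)\in K\}\bigr).
\]
The local product structure of $K$ shows that $\ell$ is positive and continuous on $L$. It also shows that the values of $\ell$ at points of leaf distance at most $1$ are uniformly comparable.

The map $(q,r)\mapsto\Phi_r(q)$ is injective on $\{q\in L,\ 0<r<\ell(q)\}$, and its Jacobian is bounded below. Since $M$ has finite volume, $\int_L\ell\,dA<\infty$.

The leaf $L$ is complete and noncompact, so it contains a minimizing geodesic ray $\gamma\colon[0,\infty)\to L$ of unit speed. The balls of radius $1/2$ about the points $\gamma(n)$, $n=0,1,\dots$, are disjoint, and their areas are bounded below. Writing $\ell(t)=\ell(\gamma(t))$, we conclude that
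\[
\int_0^\infty\ell(t)\,dt<\infty,\qquad \lim_{t\to\infty}\ell(t)=0 .
\]
Discarding an initial part of $\gamma$, we may assume that $\ell(t)<r_0$ for all $t$.

A path $t\mapsto\Phi_{r(t)}(\gamma(t))$ is horizontal precisely when
\begin{equation}\label{ode}
r'=H(t,r),\qquad H(t,r)=-(\Phi_r^*\eta)(\gamma'(t)).
\end{equation}
We have $H(t,0)=0$, and $\di_r^2H$ is bounded for $|r|\le r_0$. So $H(t,r)/r$ is Lipschitz in $r$, with a constant $A$ independent of $t$. By Lemma \ref{l4.1}, $\ell(t)$ is a solution of \eqref{ode}. For any other solution $r(t)$, the quotient $z=r/\ell$ satisfies
\[
|z'|=|z|\,\Bigl|\frac{H(t,r)}{r}-\frac{H(t,\ell)}{\ell}\Bigr|\le2A\,\ell\,|z|
\qquad\text{as long as }|z|\le1 .
\]
Let $r_\pm$ be the solutions with $z(0)=\pm\frac12\exp(-2A\int_0^\infty\ell\,dt)$. By Gronwall's inequality they exist for all $t\ge0$ and satisfy $|r_\pm(t)|\le\ell(t)$.

Consider the segments $S_t=\{\Phi_r(\gamma(t))\colon r_-(t)\le r\le r_+(t)\}$. In a chart, each endpoint of $S_t$ either stays in one plaque of $K$ or stays outside $K$. Hence the transverse mass of $S_t$ does not depend on $t$. It is positive, because $\gamma(0)\in K$ is an interior point of $S_0$. But the length of $S_t$ tends to zero, which is a contradiction.
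\end{proof}

\begin{proof}[Proof of Proposition \ref{p3.4}]
We may assume that $Z$ is nonempty. Fix $\rho$ and put
\[
c_0=\sup_{f\in\cC^\infty(X,\R)}\ \min_Z\,(\kappa_\rho+\Delta f).
\]
By \eqref{change} we must show that $c_0>0$. Suppose that $c_0\le0$.

In $\cC(Z,\R)$, the affine space of all functions $\kappa_\rho+\Delta f$ is disjoint from the open convex set $\{g\colon g>c_0\}$. The Hahn--Banach theorem gives a nonzero signed measure $\mu$ on $Z$ such that $\int(\kappa_\rho+\Delta f)\,d\mu\le\int g\,d\mu$ for all such $f$ and $g$. Then $\mu$ is positive, and we normalize it to have mass one. It follows that $\mu$ is harmonic and $\int\kappa_\rho\,d\mu\le c_0$.

Given $\e>0$, choose $f$ such that $\kappa'=\kappa_{e^{-f}\rho}\ge c_0-\e$ on $Z$. Since $c_0\le0$, we have $\max(\kappa',0)\le\kappa'-c_0+\e$ on $Z$. Proposition \ref{p4.3}, applied to $e^{-f}\rho$, gives
\[
\int|\tau|^2d\mu\le2\int(\kappa'-c_0+\e)\,d\mu\le2\e .
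\]
As $\tau$ does not depend on the defining function, $\tau=0$. By Lemma \ref{l5.1} the support of $\mu$ is $M$, and its invariant transverse measure has no atoms. So $\Sigma=M$ and (b) holds, contrary to the assumption.
\end{proof}

\section{Compact curves in the boundary}

Let $C\subset M$ be a compact curve. Cover it by finitely many charts $(z_j,w_j)$ as in Proposition \ref{p3.1}, with functions $\varphi_j$. Comparing the expressions \eqref{normal} we find
\begin{equation}\label{cocycle}
e^{\varphi_j}dw_j=e^{\varphi_k}dw_k\qquad\text{along }C .
\end{equation}
We distinguish two cases according to the class $[\alpha]\in H^1(C,\R)$ of $\alpha=d\varphi_j$. Nontrivial infinitesimal holonomy obstructs Stein neighborhoods in \cite[\S 8]{FL}. In our one-sided problem it produces a barrier.

\begin{lemma}\label{l6.1}
If $[\alpha]\ne0$, then $C$ has a barrier.
\end{lemma}

\begin{proof}
By Hodge theory there is a real function $g_0$ on $C$ such that the functions $H_j=\varphi_j-g_0$ are harmonic. The forms $\di H_j$ define a nonzero holomorphic one-form on $C$, which has finitely many zeros. Choose $g\in\cC^\infty(X,\R)$ whose restriction to $C$ is strongly subharmonic near these zeros.

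By \eqref{cocycle} the functions $e^{H_j(z_j)}w_j$ agree to first order along $C$. Patching them with a partition of unity gives a smooth complex function $v$ near $C$ with
\[
v=e^{H_j}w_j+O(|w_j|^2),\qquad \rho=-e^{g_0}\Im v+O(|v|^2).
\]
So near $C$ the set $\overline\Omega\bs C$ lies in the sector $\{v\neq0,\ -1<\arg v<\pi+1\}$. On this sector define
\[
\Psi=e^\psi,\qquad \psi=-\log|v|+(\arg v)^2+\e g .
\]
Clearly $\Psi$ tends to $+\infty$ at $C$.

We compute in the coordinates $z=z_j$ and $\zeta=\log w_j$, with $\theta=\Im\zeta$ close to $\arg v$. The fields $\di_z$, $w\di_w$ and their conjugates preserve the order of vanishing along $C$. Hence $\psi$ differs from
\[
\psi_0=-\Re\zeta-H(z)+\theta^2+\e g(z,0),\qquad H=H_j,
\]
by a function which is $O(|w|)$ together with its derivatives in $(z,\zeta)$. The complex Hessian of $e^{\psi_0}$ on the vector $a\di_z+b\di_\zeta$, divided by $e^{\psi_0}$, equals
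\[
\tfrac12|b|^2+\e g_{z\bar z}|a|^2+\bigl|(\tfrac12+i\theta)b+(H_z-\e g_z)a\bigr|^2 .
\]
Since $\theta$ is bounded, there is a constant $c>0$, independent of $\e$, such that this is at least
\[
\tfrac14|b|^2+\bigl(c\,|H_z-\e g_z|^2+\e g_{z\bar z}\bigr)|a|^2 .
\]
Near the zeros of $H_z$ we have $g_{z\bar z}>0$, and away from them $|H_z|$ is bounded below. So for a small fixed $\e>0$ the form is uniformly positive definite. The errors of size $O(|w|)$ do not affect this near $C$.
\end{proof}

We call $C$ {\em free} if it is a fiber of a proper holomorphic submersion $f$, with connected fibers, from a neighborhood $V$ of $C$ onto a plane domain, such that $M\cap V$ is the preimage of a smooth arc.

\begin{lemma}\label{l6.2}
If $[\alpha]=0$, then $C$ has a barrier or is free.
\end{lemma}

\begin{proof}
After multiplying the $w_j$ by positive constants, we may assume that the $\varphi_j$ define one function $\varphi$ on $C$. By \eqref{cocycle} the forms $dw_j$ then trivialize the conormal bundle of $C$, so Theorem \ref{ueda} applies. In case (1) we have a barrier.

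In case (2) let $f$ be holomorphic with divisor $C$. The quotient $df/dw_j$ is a holomorphic function on $C$, hence a constant, and we normalize it to be $1$. Then
\[
\rho=-e^\varphi\Im f+O(|f|^2).
\]
Near $C$ the map $f$ is a proper submersion, and we trivialize it smoothly with fiber $C$. Write $f=x+iy$. In a suitable neighborhood of $C$, the domain $\Omega$ is given by $y>\psi(z,x)$, where $z\in C$ and $\psi=O(x^2)$ is smooth.

For small $x$ put $y(x)=\max_{z\in C}\psi(z,x)$. The fiber $\{f=x+iy(x)\}$ lies in $\overline\Omega$ and meets $M$. By Lemma \ref{l2.4} (iv) it lies in $M$. Thus $\psi$ is independent of $z$, and $C$ is free.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3.5}]
Suppose that some compact curve in $M$ has no barrier. By the two lemmas it is free. The union of all free curves is open in $M$; let $W$ be one of its components. Distinct compact curves in $M$ are disjoint by Lemma \ref{l4.1}, and a free curve has a product neighborhood in $M$ filled by free curves. Hence these curves are the fibers of a proper submersion $\pi$ from $W$ onto a circle or an open interval. In the first case $W$ is compact, so $W=M$ and we are done.

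Assume that $\pi$ maps $W$ onto $(0,1)$. We may suppose that $\pi$ increases along the flow of $R$. An orbit which leaves a fiber $\pi^{-1}(t)$ and later returns to it must exit $W$ in between. Since $\pi$ is proper, the orbit crosses all levels in $(t,1)$ before exiting, and it crosses all levels in $(0,t)$ before returning. So it traverses one of the two compact sets $\pi^{-1}([1/3,1/2])$ and $\pi^{-1}([1/2,2/3])$. Its return time is therefore at least some $r_1>0$, independent of $t$. Consequently, an adapted chart whose orbit segments are shorter than $r_1$ meets each fiber in at most one plaque.

Since $W$ is not compact, there is a point $p\in\overline W\bs W$. Choose fibers $C_n$ which converge in the Hausdorff metric to a compact set $C_\infty$ containing $p$. This set is connected, contained in $\Sigma$, and saturated. It meets each sufficiently small adapted chart in at most one plaque. So $C_\infty$ is a compact curve.

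The curve $C_\infty$ is not free, for otherwise $p$ would belong to $W$. Hence it has a barrier $\Psi$, and it is disjoint from every $C_n$. For large $n$ the function $\Psi$ is strongly subharmonic on the compact curve $C_n$, which is impossible.
\end{proof}

\section{Examples}

Let $C$ be a compact Riemann surface of positive genus. The first two examples, which go back to Grauert, show that the hypotheses of Theorem \ref{t1.1} are needed.

\subsection{A Levi-flat boundary}
Let $F\to C$ be a unitary flat line bundle of infinite order, and let $\Omega_0=\{w\in F\colon|w|<1\}$. The Taylor coefficients of a holomorphic function along the zero section are sections of the bundles $F^{-k}$, and these vanish for $k\ge1$. So all holomorphic functions on $\Omega_0$ are constant. The function $\log|w|$ is pluriharmonic near $b\Omega_0$, and (b) in Theorem \ref{t1.2} holds.

\subsection{Dimension three}
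Let $G\to C$ be a Hermitian line bundle of negative curvature, and put
\[
\Omega_1=\{(w,w')\in F\oplus G\colon|w|^2+|w'|^2<1\}.
\]
The function $|w|^2+|w'|^2$ is plurisubharmonic, and strongly so where $w'\ne0$. Thus $b\Omega_1$ is pseudoconvex, and it is strongly pseudoconvex on a dense open set. However, $\Omega_1$ contains $\Omega_0$ as a closed submanifold, so it is not holomorphically convex.

\subsection{A compact curve in the boundary}
Let $H_j$ be local primitives of a nonzero real harmonic one-form on $C$. Let $X\to C$ be the flat line bundle with fiber coordinates $w_j$ related by $e^{H_j}w_j=e^{H_k}w_k$, and denote this common value by $v$. The domain $\Omega_2=\{|v|^2<\Im v\}$ is smoothly bounded, and its boundary contains the zero section. Off the zero section it is given by
\[
\Im(1/w_j)+e^{H_j}<0 .
\]
So it is pseudoconvex, and strongly so at those boundary points with $w_j\neq0$ where $dH_j\ne0$. Thus the hypotheses of Theorem \ref{t1.1} do not imply the equivalent conditions in Theorem \ref{t1.3}, and the barriers of \S 6 cannot be dispensed with.

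\medskip
Theorem \ref{t1.2} makes no assertion about the domains which satisfy (b), and we have not decided whether its two cases exclude each other.

\begin{problem}
Can a $1$-convex domain in a complex surface have a $\cC^\infty$ Levi-flat boundary whose foliation carries an invariant transverse measure with full support and without atoms?
\end{problem}

\end{document}
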